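\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\ten{\otimes}
\newcommand\co{\colon\thinspace}
\newcommand\xra{\xrightarrow}
\newcommand\id{\mathrm{id}}
\renewcommand\H{\mathrm{H}}
\newcommand\HH{\mathrm{HH}}
\newcommand\HC{\mathrm{HC}}
\newcommand\HP{\mathrm{HP}}
\newcommand\HN{\mathrm{HN}}
\newcommand\THH{\mathrm{THH}}
\newcommand\TC{\mathrm{TC}}
\newcommand\TR{\mathrm{TR}}
\newcommand\Z{\mathbb{Z}}
\newcommand\bT{\mathbb{T}}
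\newcommand\C{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cV{\mathcal{V}}
\newcommand\sF{\mathscr{F}}
\newcommand\sN{\mathscr{N}}
\newcommand\sO{\mathscr{O}}
\newcommand\m{\mathfrak{m}}
\newcommand\sfS{\mathsf{S}}
\newcommand\sfI{\mathsf{I}}
\newcommand\Ext{\mathrm{Ext}}
\newcommand\RHom{\mathbf{R}\mathrm{Hom}}
\newcommand\RG{\mathbf{R}\Gamma}
\newcommand\Map{\mathrm{Map}}
\newcommand\Perf{\mathrm{Perf}}
\newcommand\Fil{\mathrm{Fil}}
\newcommand\gr{\mathrm{gr}}
\newcommand\ch{\mathrm{ch}}
\newcommand\Fr{\mathrm{Fr}}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title[Semiregularity and the kernel of Verschiebung]{Semiregularity for dg categories,\\ and the kernel of Verschiebung}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pridham deduced the semiregularity conjectures from Goodwillie's theorem, which confines the argument to characteristic $0$ and to a restricted class of categories. We prove his theorem for deformations of arbitrary dg categories, and we determine exactly what the semiregularity map does to obstructions in characteristic $p$. For any dg category over a perfect field, and any Artinian base, it sends every obstruction to a class killed by a power of the Verschiebung of Hochschild--Witt homology. Conversely, on a quasi-compact quasi-separated scheme every such class comes from an obstruction. For local complete intersections, this extends Mumford's Bockstein criterion from divisors to all codimensions.
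\end{abstract}

\maketitle

\section*{Introduction}

For a local complete intersection $Z$ of codimension $c$ in a smooth variety $X$, Bloch's semiregularity map \cite{Blo}
\[
\tau\co \H^1(Z,\sN_{Z/X})\to \H^{c+1}(X,\Omega^{c-1}_X)
\]
compares obstructions to moving $Z$ with Hodge theory. Buchweitz and Flenner \cite{BF} generalised it to perfect complexes. Their maps are the components of the Lefschetz map
\[
\cL\co \Ext^2_{\C}(\sF,\sF)\to \HH_{-2}(\C),
\]
which is defined for an object $\sF$ of any dg category $\C$ over any ring. Over the complex numbers, Pridham \cite{Pri} proved for schemes and stacks that the image in cyclic homology of the obstruction $o(\sF)$ is the obstruction to $\ch(\sF)$ staying in the Hodge filtration. In particular, this image is zero when $X$ does not move.

His proof rests on Goodwillie's theorem \cite{Goo} that periodic cyclic homology is invariant under nilpotent extensions. That theorem is not available for general dg categories, and the noncommutative results of \cite{Pri} and of Perry \cite{Per} concern categories such as semi-orthogonal summands of $\Perf(X)$. It is also false in characteristic $p$, where $\tau$ can be non-zero on obstructions even for curves on surfaces. In that case Mumford \cite[Lecture 27]{Mum} found the correct statement: obstructions map to the span of the images of Serre's Bockstein operations, that is, to the union of the kernels of $V^n\co\H^2(X,\sO_X)\to \H^2(X,W_{n+1}\sO_X)$. Rienks \cite{Rie} has a crystalline version of Pridham's formula for varieties, for large $p$ and for bases whose maximal ideal has nilpotent divided powers.

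We remove both restrictions. The first result is Pridham's theorem with no hypothesis on the category.

\begin{theoremA}
Let $(A,\m)$ be a local Artinian algebra over its residue field $k$, where either $k$ has characteristic $0$, or $k$ has characteristic $p$ and $\m^p=0$. For any $A$-linear dg category $\C$, there is a natural equivalence
\[
\gamma\co \HP^k(\C_k)\ten_kA\to \HP^A(\C),
\]
with the following property. If $I\subset A$ is a square-zero ideal and $\sF$ is a perfect module over $\C_{A/I}$, then $\gamma(\ch(\sF_k))$ lies in the image of $\HN_0^A(\C)$ if and only if $o(\sF)$ is killed by
\[
\Ext^2(\sF,\sF\ten_{A/I}I)\xra{\cL}\pi_{-2}(\HH^A(\C)\ten_AI)\to \HC^A_{-2}(\C).
\]
\end{theoremA}

The map $\gamma$ agrees with the horizontal transport of \cite{Pri} whenever Goodwillie's theorem holds for $\C$. Theorem A is a case of a formula over arbitrary rings (Theorem \ref{horthm}). It gives a lifting theorem for semiregular objects of all smooth proper dg categories in characteristic $0$ (Corollary \ref{smoothpropercor}).

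Our main result concerns characteristic $p$, with no condition on the Artinian base. For a dg category $\C$ over a perfect field $k$, let $W_n\HH(\C)$ be the quotient of $\TR^n(\C)$ by the B\"okstedt class. Then $W_1\HH=\HH^k$, and for a smooth $k$-algebra the homotopy groups of $W_n\HH$ are the de Rham--Witt forms $W_n\Omega^q$. Set
\[
\cV(\C):=\bigcup_{n\ge0}\ker\bigl(V^n\co \HH^k_{-2}(\C)\to W_{n+1}\HH_{-2}(\C)\bigr),
\]
and write $\cV(X):=\cV(\Perf(X))$.

\begin{theoremB}
Let $k$ be a perfect field of characteristic $p$. Consider square-zero extensions $I\to A\to B$ of local Artinian $k$-algebras with residue field $k$.
\begin{enumerate}
\item For every $k$-linear dg category $\C$, every such extension and every perfect $\C_B$-module $\sF$, we have
\[
\cL(o(\sF))\in\cV(\C)\ten_kI.
\]
\item If $X$ is a quasi-compact quasi-separated $k$-scheme and $\eta\in\cV(X)$, then there are such an extension, a non-zero $\epsilon\in I$ and a perfect complex $\sF$ on $X_B$ with $\cL(o(\sF))=\eta\ten\epsilon$.
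\end{enumerate}
\end{theoremB}

Thus the semiregularity map of $X$ annihilates all obstructions if and only if all the maps $V^n$ are injective on $\HH^k_{-2}(X)$. No smoothness, properness, liftability, degeneration or torsion-freeness is assumed, and $p$ is arbitrary. Applying (1) to complexes with support gives Mumford's theorem in every codimension (Corollary \ref{blochcor}):

\begin{corollary*}
For $X$ smooth over $k$ and $Z\subset X$ a local complete intersection of codimension $c$, all obstructions to deforming $Z$ in $X$ are annihilated by
\[
\H^1(Z,\sN_{Z/X})\xra{\tau}\H^{c+1}(X,\Omega_X^{c-1})\to\varinjlim\nolimits_V\H^{c+1}(X,W_n\Omega_X^{c-1}).
\]
\end{corollary*}

Goodwillie's proof filters the Hochschild complex by powers of the nilpotent ideal, shows that the graded pieces of positive weight have no periodic homology, and finishes with a convergence argument. Only the last step depends on the category. We avoid it, because the map to Hochschild homology relative to $A$ kills all but finitely many steps of the filtration. This gives Theorem A. The same filtration is used to construct connections and crystals in \cite{PVV,PV}.

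In characteristic $p$, the weights divisible by $p$ do contribute. We control them with the cyclotomic Frobenius, which multiplies weights by $p$. A class in $\cV(\C)$ is the end of a finite chain of classes linked by Frobenius (Lemma \ref{chainlemma}), and we extract such a chain from the cyclotomic trace of $\sF$. For the converse, we turn a chain into a class in topological cyclic homology, and so in $K$-theory. This needs a base ring with suitable torsion in its crystalline cohomology (Lemma \ref{ringlemma}). The link between infinitesimal $K$-theory and de Rham--Witt forms goes back to Bloch and Stienstra; see \cite{Sti,Hes}.

The extensions in Theorem B(2) need not be small, although Proposition \ref{smallprop} gives conditions under which they can be chosen small. For non-constant families in characteristic $p$ with $\m^p\neq0$, we prove only the formula of Theorem \ref{horthm}.

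\tableofcontents

\subsection*{Notation and conventions}

Tensor products of complexes and spectra are derived. We write $E[1]$ for the suspension of $E$, which is opposite to the convention of \cite{Pri}. Dg categories are small and taken up to Morita equivalence. For an $A$-linear dg category $\C$ and a commutative $A$-algebra $B$, we write $\C_B$ for the category of perfect $\C\ten_AB$-modules.

The Hochschild complex $\HH^A(\C)$ carries an action of the circle $\bT$, and $\HH^A(\C_B)\simeq\HH^A(\C)\ten_A\HH^A(B)$. Its homotopy orbits, homotopy fixed points and Tate construction are $\HC^A(\C)$, $\HN^A(\C)$ and $\HP^A(\C)$. We write $\ch(\sF)$ for the Chern character in $\HN_0$, and for its images in $\HP_0$ and $\HH_0$.

For a complex $E$ with $\bT$-action, there are a projection $\sfI\co E\to E_{h\bT}$ and an exact triangle
\[
E^{h\bT}\xra{\can}E^{t\bT}\xra{\sfS}E_{h\bT}[2].
\]
Let $u\in\pi_{-2}\Z^{h\bT}$ be the generator. It acts invertibly on $E^{t\bT}$, and $E^{h\bT}/u\simeq E$. Hence $u^{-1}\can$ and the forgetful map give
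\begin{equation}\label{cartesian}
E^{h\bT}[2]\simeq E^{t\bT}\times^h_{\sfS,\,E_{h\bT}[2],\,\sfI}E[2].
\end{equation}

\section{Horizontal sections for dg categories}

In this section, $A$ is any commutative ring and $\ten=\ten_A$.

\subsection{Goodwillie's filtration}\label{filsn}

Take a decreasing multiplicative filtration of $A$ by ideals, with $\Fil^0A=A$. Forming the cyclic bar construction in filtered $A$-modules gives a $\bT$-equivariant filtration on $H:=\HH^A(A)\simeq A$, with
\[
\gr\, H\simeq\HH^A(\gr A),\qquad \pi_0\Fil^wH=\Fil^wA.
\]
Multiplication gives equivariant maps $\pi\co\Fil^wH\to\Fil^wA$, for the trivial action on the target. Write $H_r:=H/\Fil^rH$. Then $H_1\simeq\HH^A(A/\Fil^1A)$, and if $\Fil^rA=0$ we have a map $\pi\co H_r\to A$. The same remarks apply to $\THH(A)$.

\begin{lemma}\label{grlemma}
If $w>0$ is invertible in $A$, then $(M\ten\gr^wH)^{t\bT}\simeq0$ for every complex $M$ of $A$-modules with $\bT$-action.
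\end{lemma}
\begin{proof}
The ring map $\gr A\to(\gr A)[t]$ sending $a$ to $at^{\deg a}$ is split by $t\mapsto1$. So $\gr^wH$ is an equivariant retract of $\gr\,H\ten_{\Z}\HH^{\Z}(\Z[t])_w$. The last factor is the chain complex of $\bT/C_w$, which becomes that of $\bT$ on inverting $w$. Thus $M\ten\gr^wH$ is a retract of an induced module, and its Tate construction vanishes.
\end{proof}

\begin{definition}
Let $J\subset A$ be an ideal with $J^r=0$, where $(r-1)!$ is invertible in $A$. Using the $J$-adic filtration and Lemma \ref{grlemma}, define $\gamma_J$ to be the composite
\[
(M\ten\HH^A(A/J))^{t\bT}\xleftarrow{\sim}(M\ten H_r)^{t\bT}\xra{\pi}M^{t\bT}.
\]
For $M=\HH^A(\C)$, this is a map $\HP^A(\C_{A/J})\to\HP^A(\C)$.
\end{definition}

This is independent of $r$ and natural in $(A,J,M)$, and $\gamma_0=\id$. It is defined for every square-zero ideal. If $I\subset J$, then the $I$-adic filtration maps to the $J$-adic filtration, so
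\begin{equation}\label{compat}
\gamma_I=\gamma_J\circ(\text{reduction from }A/I\text{ to }A/J).
\end{equation}

\subsection{The semiregularity map}

Let $I\subset A$ be a square-zero ideal and $B=A/I$. For $\sF\in\C_B$, the Lefschetz map
\[
\cL\co\RHom(\sF,\sF\ten_BI)\to\HH^B(\C_B)\ten_BI\simeq\HH^A(\C)\ten I
\]
is the inclusion of $0$-simplices in the Hochschild complex. See \cite{Pri} for its comparison with the maps of \cite{BF}.

The fibre of $B\ten B\to B$ is $1$-connective with $\pi_1=I$. It therefore gives a map of bimodules $\kappa\co B\to I[2]$, the product of the universal Atiyah class with the Kodaira--Spencer class of the extension. The obstruction to lifting $\sF$ to $\C$ is
\[
o(\sF)=\sF\ten_B\kappa\co\sF\to\sF\ten_BI[2]
\]
(compare \cite{HT}). This classifies the pullback of $\sF$ along the derivation $B\to B\oplus I[1]$, so up to sign it is the class used in \cite{Pri}.

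\begin{definition}
Let $\theta$ be the non-equivariant map $\HH^A(B)\xra{\kappa}\HH^A(B,I[2])\to I[2]$, the second arrow being multiplication.
\end{definition}

The $0$-simplices split off from $\HH^A(B)$, with a $2$-connective complement whose $\pi_2$ is $I$. So an $A$-linear map $\HH^A(B)\to I[2]$ is determined by its restriction to $B$ and its effect on $\pi_2$. The map $\theta$ is null on $B$, because $B\ten B\to B$ has an $A$-linear section, and it is $\pm\id$ on $\pi_2$.

\begin{lemma}\label{thetalemma}
We have $\cL(o(\sF))=(\id\ten\theta)(\ch(\sF))$, where $\ch(\sF)\in\pi_0(\HH^A(\C)\ten\HH^A(B))$.
\end{lemma}
\begin{proof}
For a $B\ten B$-module $L$, the inclusion of $0$-simplices
\[
\RHom(\sF,\sF\ten_BL)\to\HH^A(\C)\ten\HH^A(B,L)
\]
is natural in $L$. For $L=B$ it sends $\id_{\sF}$ to $\ch(\sF)$. Apply naturality to $\kappa$, and then pass to Hochschild homology over $B$.
\end{proof}

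\begin{proposition}\label{sqzeroprop}
For any complex $M$ of $A$-modules with $\bT$-action, the map
\[
\sfS\circ\gamma_I\circ\can\co(M\ten\HH^A(B))^{h\bT}\to M_{h\bT}[2]
\]
is homotopic, naturally in $M$ and up to a universal sign, to the composite
\[
(M\ten\HH^A(B))^{h\bT}\to M\ten\HH^A(B)\xra{\id\ten\theta}M\ten I[2]\to M[2]\xra{\sfI}M_{h\bT}[2].
\]
\end{proposition}
\begin{proof}
Use the $I$-adic filtration, and put $G=\gr^1H$. There is an exact triangle $G\to H_2\to H_1\xra{\partial}G[1]$. Since $(M\ten G)^{t\bT}\simeq0$, the norm map of $M\ten G$ is an equivalence. Applying the norm triangle to each term shows that $\sfS\gamma_I\can$ is, up to sign,
\[
(M\ten H_1)^{h\bT}\xra{\partial}(M\ten G)^{h\bT}[1]\xleftarrow{\sim}(M\ten G)_{h\bT}[2]\xra{\pi}M_{h\bT}[2].
\]

Now $G$ is the part of the cyclic bar construction of $B\oplus I$ with exactly one factor $I$. This is the free cyclic object on the simplicial object computing $P:=\HH^A(B,I)$, so $G\simeq\bT_+\wedge P$. Hence $(M\ten G)_{h\bT}\simeq M\ten P$, and the last arrow above is induced by the multiplication $P\to I$ followed by $\sfI$. The inverse of the norm is, up to sign, the forgetful map followed by the collapse $G\to P[1]$ onto the top cell of $\bT$. So it suffices to show that the composite
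\[
\theta'\co H_1\xra{\partial}G[1]\to P[2]\to I[2]
\]
is $\pm\theta$.

The $0$-simplices give a map from the triangle $I\to A\to B$ to $G\to H_2\to H_1$, and $I\to G$ factors through the bottom cell. So $\theta'$ is null on $B$. Since $H\simeq A$ and $\pi_0\Fil^2H=0$, we have $\pi_1H_2=0$. Therefore $\pi_2H_1\to\pi_1G$ is surjective, and $\theta'$ induces a surjective endomorphism of $I$ on $\pi_2$. This endomorphism is natural in $(A,I)$. For $(\Z[x]/x^2,(x))$ it must be $\pm1$, and every element of $I$ is an image of $x$.
\end{proof}

\subsection{Horizontal sections}

\begin{theorem}\label{horthm}
Let $I\subset J$ be ideals in a commutative ring $A$, with $I^2=0$, $J^r=0$ and $(r-1)!$ invertible. For any $A$-linear dg category $\C$ and any $\sF\in\C_{A/I}$, we have
\[
\sfS\gamma_J(\ch(\sF_{A/J}))=\pm\,\sfI\cL(o(\sF))\quad\text{in }\HC^A_{-2}(\C).
\]
\end{theorem}
\begin{proof}
By \eqref{compat}, the left-hand side is $\sfS\gamma_I(\ch(\sF))$. Apply Proposition \ref{sqzeroprop} and Lemma \ref{thetalemma}.
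\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\gamma$ be the $A$-linear extension of $\HP^k(\C_k)\to\HP^A(\C_k)\xra{\gamma_{\m}}\HP^A(\C)$. For finite $A$-modules $L$, it induces maps $\HP^k(\C_k)\ten_kL\to(\HH^A(\C)\ten L)^{t\bT}$. Both sides are exact in $L$, and for $L=k$ the map is the identity, by naturality for $A\to k$. So $\gamma$ is an equivalence. The rest is Theorem \ref{horthm}, since the image of $\HN_0$ in $\HP_0$ is the kernel of $\sfS$.
\end{proof}

\begin{remark}
By \eqref{compat} with $I=0$, the map $\gamma$ sends the reduction of any $x\in\HP^k_0(\C)$ to the image of $x$ in $\HP_0^A(\C)$. So it is the transport of \cite{Pri} whenever $\HP^k(\C)\to\HP^k(\C_k)$ is an equivalence. For a scheme in characteristic $0$, the components of Theorem \ref{horthm} in the Hodge decomposition are Pridham's formulae for the individual $\ch_i$. The homotopies used are natural in $\C$, so they also pass to the limit over affine charts of a stack.
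\end{remark}

\section{The semiregularity map in characteristic $p$}

In this section and the next, $k$ is a perfect field of characteristic $p$. We write $T:=\THH(k)$ and $T_{\C}:=\THH(\C)$, and tensor products of spectra are over $T$.

\subsection{Cyclotomic modules}

We use the following facts from \cite[\S IV.4]{NS} and \cite[\S 6]{BMS}; see also \cite[\S 2]{Mat}. The spectrum $T$ is a $\bT$-equivariant $\Z$-algebra, with
\[
\pi_*T=k[\mu],\qquad\pi_*T^{h\bT}=W(k)[\mu,u]/(\mu u-p),\qquad\pi_*T^{t\bT}=W(k)[u^{\pm1}],
\]
where $\mu$ has degree $2$. The Frobenius $\varphi\co T\to T^{tC_p}$ identifies its target with $T[\mu^{-1}]$, and on fixed points $\varphi(\mu)=u^{-1}$. The functor $\C\mapsto T_{\C}$ to cyclotomic $T$-modules is symmetric monoidal, and $T_{\C}/\mu\simeq\HH^k(\C)$. The Chern character of an object lifts to its cyclotomic trace, an element $x$ of $\TC^-_0(\C)=\pi_0T_{\C}^{h\bT}$ with $\can x=\varphi x$.

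For a filtered algebra, the Frobenius of $\THH$ maps $\Fil^w$ to $(\Fil^{pw})^{tC_p}$. For a graded algebra, it maps the weight $w$ summand $\THH_w$ to $(\THH_{pw})^{tC_p}$ \cite[Appendix A]{AMMN}. The latter extends to gradings by $\Z[1/p]_{\ge0}$ on taking filtered colimits.

We will not need $T_{\C}$ to be bounded below, for the following reason. Let $E$ be any equivariant $T$-module, and $m\ge1$. Then $(E_{hC_{p^m}})^{t\bT}$ is a module over $(\Z^{hC_{p^m}})^{t\bT}$, in which the Euler class $p^mu$ of $\bT/C_{p^m}$ is invertible. The $C_{p^a}$-Tate construction is the $\bT$-Tate construction modulo $p^a$ \cite[Lemma IV.4.12]{NS}. Therefore
\begin{equation}\label{orbit}
(E_{hC_{p^m}})^{t\bT}\text{ is $p$-adically zero, and }(E_{hC_{p^m}})^{tC_{p^a}}\simeq0.
\end{equation}
In particular, $(E^{tC_p})^{h\bT}$ is the $p$-completion of $E^{t\bT}$, and from now on $E^{t\bT}$ means this completion. Completion has no effect when $E$ is bounded below, or has the form $E'\ten Y_j$ for the modules $Y_j$ which we now define.

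\begin{definition}
For $j\ge0$, let $Y_j$ be the cofibre of the equivariant map $p^j\mu\co T[2]\to T$. Thus $Y_0=k$. The relation $\varphi(p^{j+1}\mu)=\can(p^j\mu)$ identifies $Y_j^{tC_p}$ with $Y_{j+1}\ten_{T,\varphi}T^{tC_p}$, so it gives an equivariant map
\[
\varphi\co Y_{j+1}\to Y_j^{tC_p}.
\]
\end{definition}

Here and below, $C_p$-Tate constructions are $T$-modules through $\varphi$. Tensoring with the Frobenius of $T_{\C}$ gives maps $\varphi\co(T_{\C}\ten Y_{j+1})^{h\bT}\to(T_{\C}\ten Y_j)^{t\bT}$.

\begin{lemma}\label{liftlemma}
Let $E$ be a connective equivariant $T$-module with $\pi_1E=0$, and consider equivariant $T$-linear maps up to homotopy.
\begin{enumerate}
\item Every map $E\to Y_j^{tC_p}$ has the form $\varphi\circ f$, for some $f\co E\to Y_{j+1}$.
\item Every map $Y_{j+1}\to E^{tC_p}$ has the form $s^{tC_p}\circ\varphi$, for some $s\co Y_j\to E$.
\end{enumerate}
\end{lemma}
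\begin{proof}
(1) The module $Q=T[\mu^{-1}]/T$ has homotopy groups in degrees $-2,-4,\ldots$. Since $p=0$ in $\pi_0T$, the cofibre $Y_{j+1}\ten Q$ of $\varphi$ is non-equivariantly $Q\oplus Q[3]$. Its connective cover is therefore $k[1]$. As $\tau_{\le1}E=\pi_0E$, the obstruction to lifting lies in $\Ext^1(\pi_0E,k)$. This group can be computed in the heart of the category of equivariant $T$-modules. The heart is the category of $k$-vector spaces, so the group is zero.

(2) The spectrum $\Map(Y_j,E)$ is the fibre of $p^j\mu\co E^{h\bT}\to E^{h\bT}[-2]$, and $\Map(Y_{j+1},E^{tC_p})$ is the fibre of the same operator on $E^{t\bT}$. The map between them is induced by $\can$. Its cofibre is thus the fibre of a map $E_{h\bT}[2]\to E_{h\bT}$. This has $\pi_0=0$, because $E$ is connective and $\pi_1E_{h\bT}$ is a quotient of $\pi_1E$.
\end{proof}

\subsection{Hochschild--Witt homology}

We use the formula
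\[
\TR^n(\C)=\fib\Bigl(\prod_{j=0}^{n-1}T_{\C}^{hC_{p^{n-1-j}}}\to\prod_{j=0}^{n-2}(T_{\C}^{tC_p})^{hC_{p^{n-2-j}}}\Bigr),\qquad(x_j)\mapsto(\can x_j-\varphi x_{j+1})
\]
of \cite[Theorem II.4.10]{NS}, taking it as the definition if $T_{\C}$ is unbounded. Restriction $\TR^n\to\TR^{n-1}$ forgets the index $j=0$. By \eqref{orbit} its fibre is $(T_{\C})_{hC_{p^{n-1}}}$, and the Verschiebung $V^{n-1}$ is the composite $T_{\C}\to(T_{\C})_{hC_{p^{n-1}}}\to\TR^n(\C)$.

The sequence $(p^j\mu)_j$ defines a class $\mu_n\in\pi_2\TR^n(k)^{h\bT}$. Its component of index $0$ is $\mu$, so it is a polynomial generator of $\TR^n_*(k)$ over $W_n(k)$ \cite[\S 5]{HM}.

\begin{definition}
Set $W_n\HH(\C):=\TR^n(\C)/\mu_n$, with the induced map $V^{n-1}\co\HH^k(\C)\to W_n\HH(\C)$.
\end{definition}

For a smooth $k$-algebra $R$, Hesselholt's theorem \cite[Theorem B]{Hes} says that $\TR^n_*(R)=W_n\Omega^*_R[\mu_n]$. So $W_n\HH_q(R)=W_n\Omega_R^q$, compatibly with $V$. The name is borrowed from Kaledin \cite{Kal}, whose theory Mao \cite{Mao} relates to $\THH$; we need no comparison with their constructions. Since $V$ is semilinear and $k$ is perfect, $\cV(\C)$ is a $k$-subspace of $\HH^k_{-2}(\C)$.

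\begin{definition}
A \emph{chain} of length $n$ for $\eta\in\HH^k_{-2}(\C)$ is a sequence of elements $x_j\in\pi_0(T_{\C}\ten Y_j)^{h\bT}$, for $1\le j\le n$, with
\[
x_n=0,\qquad\can x_j=\varphi x_{j+1}\quad(1\le j<n),\qquad\sfS\varphi x_1=\sfI\eta\in\HC^k_{-2}(\C).
\]
\end{definition}

\begin{lemma}\label{chainlemma}
A class $\eta$ lies in $\cV(\C)$ if and only if it admits a chain.
\end{lemma}
\begin{proof}
By \eqref{orbit}, the restriction $\TR^n(\C)\to T_{\C}$ to the last index is a $p$-adic equivalence on $\bT$-Tate constructions. Take $\bT$-fixed points in the formula for $\TR^n$, then take the fibre of the map to the Tate construction, and divide by $\mu_n$. This gives
\[
W_n\HH(\C)_{h\bT}[1]\simeq\fib\Bigl(\can-\varphi\co\prod_{j=0}^{n-1}(T_{\C}\ten Y_j)^{h\bT}\to\prod_{j=0}^{n-1}(T_{\C}\ten Y_j)^{t\bT}\Bigr).
\]
The terms of index $0$ form $\HC^k(\C)[1]$, and their inclusion sends $\sfI\eta$ to $\sfI V^{n-1}\eta$. The connecting map from the remaining terms sends $(x_j)_{j\ge1}$ to $\pm\sfS\varphi x_1$. So $\eta$ has a chain of length $n$ if and only if $\sfI V^{n-1}\eta=0$. In particular, every element of $\cV(\C)$ has a chain.

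Conversely, suppose that $\sfI V^{n-1}\eta=0$. The homotopy groups of $W_n\HH(\C)$ are $p$-power torsion, so its $\bT$-orbits are the colimit of its $C_{p^m}$-orbits. Hence $V^{n-1}\eta$ dies in $W_n\HH(\C)_{hC_{p^m}}$ for some $m$. The calculation above, with $C_{p^m}$ in place of $\bT$, identifies this spectrum with the part of $W_{n+m}\HH(\C)$ of indices $j<n$. The map $V^{n+m-1}$ factors through that part, so it kills $\eta$.
\end{proof}

\subsection{Annihilation of obstructions}

\begin{proof}[Proof of Theorem B(1)]
Fix a $k$-linear map $\lambda\co A\to k$, and let $\eta=(\id\ten\lambda)\cL(o(\sF))$. By Lemma \ref{chainlemma}, it suffices to find a chain for $\pm\eta$. Let $\m$ be the maximal ideal of $A$, and choose $n$ such that $N:=p^{n-1}$ satisfies $\m^N=0$.

\emph{Filtrations.} Choose a surjection $k[z_1,\ldots,z_e]\to A$, and put
\[
A':=A\ten_{k[z_1,\ldots,z_e]}k[z_1^{1/p^\infty},\ldots,z_e^{1/p^\infty}].
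\]
This is faithfully flat over $A$, so we may extend $\lambda$ to $A'$. Its Frobenius is surjective, so $\THH_1(A')=\Omega^1_{A'}=0$. For $w\ge1$, set
\[
\Fil^wA:=\begin{cases}I&w\le N,\\0&w>N,\end{cases}\qquad\qquad\Fil^wA':=(\m^w+I\m^{w-N})A',
\]
where $\m^i=A$ for $i\le0$. Both filtrations are multiplicative because $I^2=0$. The map $A\to A'$ is filtered, $\Fil^1A'=\m A'$, and $\Fil^{pN}A'=0$.

For $0\le j\le n$, let $Z_j:=\THH(A')/\Fil^{p^{n-j}}$. These modules are connective. Since $\pi_0\Fil^w\THH(A')=\Fil^wA'$ injects into $A'$, we have $\pi_1Z_j=0$. The filtered Frobenius gives maps $\varphi\co Z_{j+1}\to Z_j^{tC_p}$.

\emph{Maps to $Y_j$.} Let $f_0$ be the composite $Z_0\xra{\pi}A'\xra{\lambda}k=Y_0$. Lemma \ref{liftlemma}(1) gives successively maps $f_j\co Z_j\to Y_j$, for $j\le n$, with
\begin{equation}\label{feq}
\varphi\circ f_{j+1}\simeq f_j^{tC_p}\circ\varphi.
\end{equation}
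For $1\le w\le N$ we have $\THH(A)/\Fil^w\simeq\THH(B)$. So $A\to A'$ induces maps $q_j\co\THH(B)\to Z_j$ for $1\le j\le n$, which commute with Frobenius. The last of them is induced by $B\to k\to A'/\m A'$.

\emph{The chain.} Let $x\in\pi_0(T_{\C}\ten\THH(B))^{h\bT}$ be the cyclotomic trace of $[\sF]-[\sF_k\ten_kB]$. For $1\le j\le n$, put $x_j:=f_jq_j(x)$. Then $x_n=0$, because $x$ vanishes over $k$. For $1\le j<n$, the equation $\varphi x=\can x$ and \eqref{feq} give $\varphi x_{j+1}=\can x_j$.

It remains to calculate $\sfS\varphi x_1$. Let $U:=\THH(A)/\Fil^{pN}$. The filtered Frobenius
\[
\tilde\varphi\co\THH(B)\simeq\THH(A)/\Fil^N\to U^{tC_p}
\]
lifts the Frobenius of $\THH(B)$. By \eqref{feq} with $j=0$, we have $\varphi x_1=\lambda\pi(\tilde\varphi x)$.

The filtration on $A$ is the $I$-adic filtration with its indices multiplied by $N$. So $U$ maps to the complex $H_2$ of \S\ref{filsn} for the $I$-adic filtration, compatibly with the maps to $H_1=\HH^A(B)$ and to $A$. Put $M=\HH^k(\C)\ten_kA$. The image of $\tilde\varphi x$ in $\pi_0(M\ten_AH_2)^{t\bT}$ lifts the image of $\varphi x=\can x$ in $\HP_0^A(\C_B)$. By the definition of $\gamma_I$, this means that
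\[
\pi(\tilde\varphi x)=\gamma_I\bigl(\ch(\sF)-\ch(\sF_k\ten_kB)\bigr).
\]
The object $\sF_k\ten_kB$ lifts to $A$. So Theorem \ref{horthm} with $J=I$ gives $\sfS\varphi x_1=\pm\sfI\eta$.
\end{proof}

\section{Realising the kernel of Verschiebung}

\subsection{Torsion in the base}

\begin{definition}
A \emph{bounded algebra} is a commutative $k$-algebra $R$, graded by $\Z[1/p]_{\ge0}$, with $R_0=k$ and $R_w=0$ for $w\gg0$.
\end{definition}

Finitely generated graded subalgebras of a bounded algebra are local Artinian with residue field $k$. For $g\in\TC_0^-(R)$, write $\bar g$ for its image in $\THH_0(R)=R$.

Torsion in divided power envelopes was found by Berthelot and Ogus \cite{BO}. We need torsion which remains visible in the ring itself. The colimit in the next proof adapts Gabber's example in \cite{Bha}.

\begin{lemma}\label{ringlemma}
For each $n\ge1$, there are a bounded algebra $R$ with surjective Frobenius and an element $g\in\TC^-_0(R)$ of weight $p^n$, such that $p^ng=0$ and $\bar g^{p^{n-1}}\ne0$.
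\end{lemma}
\begin{proof}
We use three results from \cite[\S 6, Theorems 7.1 and 8.17]{BMS}. If $S$ is perfect, then $\TC_0^-(S)=W(S)$. If $S'$ is the quotient of $S$ by a regular sequence, then $\THH_*(S')$ is concentrated in even degrees. Moreover $\TC_0^-(S')$ is then the Nygaard completion of the divided power envelope of $W(S)\to S'$.

Take variables $z_1,\ldots,z_L$ of weight $1$, and form the Witt vector
\[
f=(f_0,f_1,\ldots):=[z_1]+\cdots+[z_L].
\]
Then $f_j\in k[z_1,\ldots,z_L]$ has weight $p^j$. Let $G$ be the kernel of $\Fr^n$ on the group scheme $W_{n+1}$. We claim that for large $L$, the map
\begin{equation}\label{OG}
\sO(G)=k[y_0,\ldots,y_n]/(y_j^{p^n})_j\to k[z_1,\ldots,z_L]/(z_i^{p^n})_i,\qquad y_j\mapsto f_j,
\end{equation}
is injective. As $L$ grows, the schematic images in the finite group scheme $G$ stabilise to a subgroup $G'$. The Cartier dual of $G$ is the kernel of $\Fr^{n+1}$ on $W_n$. Its point $(a_0,\ldots,a_{n-1})$ pairs with $[z]$ to give $\prod_jE(a_jz^{p^j})$, where $E$ is the Artin--Hasse exponential \cite[III.4]{Dem}. If this product is $1$ modulo $z^{p^n}$, then looking at the lowest term shows that all the $a_j$ vanish. So $G/G'$ has trivial dual, and $G'=G$. Fix $L$ for which \eqref{OG} is injective.

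For $e\ge0$, take variables $z_{i,a}$ of weight $p^{-e}$, for $1\le i\le L$ and $1\le a\le p^e$, and let
\[
R^{(e)}:=k[z_{i,a}^{1/p^\infty}]/(z_{i,a}^{p^n}).
\]
Identify the variables of $R^{(0)}$ with the $z_i$. Define $R^{(e)}\to R^{(e+1)}$ by sending $z_{i,a}$ to $z_{i,pa-p+1}\cdots z_{i,pa}$, and likewise for $p$-power roots. These maps send distinct non-zero monomials to distinct non-zero monomials, so they are injective. Their colimit $R^{(\infty)}$ has weights less than $Lp^n$.

The groups $\THH_*(R^{(\infty)})$ are even, so an element of $\TC_0^-(R^{(\infty)})$ divisible by every power of $u$ is zero. Each $[z_{i,a}]^{p^n}$ has image $0$ in the ring, so it is divisible by $u$. For every $e$, the element $[z_i]^{p^n}$ is a product of $p^e$ such elements. It is therefore zero, and hence
\begin{equation}\label{Fnf}
\sum_{j\ge0}p^j[f_j^{p^{n-j}}]=\Fr^n(f)=\sum_i[z_i]^{p^n}=0\quad\text{in }\TC_0^-(R^{(\infty)}).
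\end{equation}

Set $R:=R^{(\infty)}/(f_0,\ldots,f_{n-1})$. For $j<n$, the map $k[y^{1/p^\infty}]/(y)\to R$ sending $y$ to $f_j$ provides divided powers $[f_j]^{[m]}\in\TC_0^-(R)$. For $m>0$ these have image $0$ in $R$. Since $p^s$ divides $(p^s)!$, we may define
\[
g:=\sum_{j<n}\frac{(p^{n-j})!}{p^{n-j}}\,[f_j]^{[p^{n-j}]}+\sum_{j\ge n}p^{j-n}[f_j^{p^{n-j}}].
\]
Then $p^ng=0$ by \eqref{Fnf}, and $\bar g=f_n$. Both properties persist when we replace $g$ by its component of weight $p^n$.

Finally, $\sO(G)$ is self-injective, so the injection $\sO(G)\to R^{(\infty)}$ splits as a map of $\sO(G)$-modules. It therefore stays injective modulo $(y_0,\ldots,y_{n-1})$. Thus $k[y_n]/(y_n^{p^n})$ injects into $R$, and $f_n^{p^{n-1}}\neq0$.
\end{proof}

\begin{lemma}\label{slemma}
For $R$ and $g$ as in Lemma \ref{ringlemma}, put $w=p^{2n-1}$. There are equivariant $T$-linear maps $s_j\co Y_j\to\THH(R)_{w/p^j}$, for $0\le j<n$, such that
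\[
\varphi\circ s_{j+1}\simeq s_j^{tC_p}\circ\varphi\quad(j<n-1),\qquad\varphi\circ s_0\simeq0,
\]
and $\delta:=\overline{s_0(1)}\in R_w$ is non-zero.
\end{lemma}
\begin{proof}
We have $\THH_1(R)=\Omega^1_R=0$, so Lemma \ref{liftlemma}(2) applies to each weight summand. Since $\varphi(p^n\mu)\can g=p^nu^{-1}\can g=0$, the element $\can g$ extends to a map $Y_n\to(\THH(R)_{p^n})^{tC_p}$. That lemma turns it into $s_{n-1}$. It then gives $s_j$ from $\varphi\circ s_{j+1}$, by descending induction.

Every map from $Y_0=T/\mu$ to a $C_p$-Tate construction is null, because $\varphi(\mu)$ is invertible. So $\varphi\circ s_0\simeq0$. The composite $\THH(R)\xra{\varphi}\THH(R)^{tC_p}\xra{\pi}R^{tC_p}$ is the $p$th power map on $\pi_0$ \cite[\S IV.1]{NS}. Hence $\delta=\bar g^{p^{n-1}}$.
\end{proof}

\subsection{Obstructed complexes}

Let $X$ be a quasi-compact quasi-separated $k$-scheme. Then $T_X:=\THH(X)$ is bounded below, by Zariski descent \cite{BM}. For a square-zero extension $I\to A\to B$ of $k$-algebras, we also write $\theta$ for the composite
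\[
\TC_0^-(X_B)\to\HH_0^A(X_B)\xra{\id\ten\theta}\HH^k_{-2}(X)\ten_kI.
\]

\begin{lemma}\label{artinlemma}
Let $I\to A\to B$ be a graded square-zero extension of bounded algebras, and $v>0$. Suppose given $\zeta_i\in\pi_0(T_X\ten\THH(B)_{p^iv})^{h\bT}$ for $i\ge0$, with $\can\zeta_0=0$ and $\can\zeta_{i+1}=\varphi\zeta_i$. Then there are a finitely generated graded subalgebra $A'\subset A$, with image $B'\subset B$, and a perfect complex $\sF$ on $X_{B'}$, whose obstruction for $A'\to B'$ satisfies
\[
\cL(o(\sF))=\sum_i\theta(\zeta_i)\quad\text{in }\HH^k_{-2}(X)\ten_k(A'\cap I)\subset\HH^k_{-2}(X)\ten_kI.
\]
\end{lemma}
\begin{proof}
Let $B$ have weights at most $D$, and let $B'\subset B$ be a graded subalgebra. In degree $m$, the Hochschild complex of $B'$ has weights at most $(m+1)D$. So $\HH^k(B')_w$ is $(w/D-1)$-connective, and hence so is $\THH(B')_w$. Thus the connectivity of $E_i(B'):=T_X\ten\THH(B')_{p^iv}$ tends to infinity with $i$, uniformly in $B'$. In particular, the sum in the statement is finite.

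The $\zeta_i$ lift to a class in $\pi_0\TC(E(B))$, where $E(B')$ is the cyclotomic spectrum $\bigoplus_iE_i(B')\simeq\prod_iE_i(B')$. Since $\varphi$ raises $i$, the spectrum $\TC(E(B'))$ is the limit of a tower with layers $E_i(B')_{h\bT}[1]$. By the connectivity bound, $\pi_0\TC(E(B'))$ commutes with filtered unions of subalgebras $B'$. So our class comes from a finitely generated $B'$.

It then defines a class in $\pi_0$ of the fibre of $\TC(X_{B'})\to\TC(X)$. The cyclotomic trace identifies relative $K$-theory with relative $\TC$ for nilpotent ideals (\cite[Theorem 7.0.0.2]{DGM}, with Zariski descent \cite{TT,BM}). So the class is the trace of a perfect complex $\sF$ on $X_{B'}$. Choose $A'$ mapping onto $B'$, and apply Lemma \ref{thetalemma} and naturality of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem B(2)]
We may assume that $\eta\ne0$. Choose a chain $(x_j)$ for $\eta$, of length $n$. By \eqref{cartesian}, there is a class $y\in\HN^k_{-2}(X)$ lifting $\eta$, with $u^{-1}\can y=\varphi x_1$. Take $R$, $w$, $s_j$ and $\delta$ from Lemma \ref{slemma}. In $\TC^-_*(X_R)$, put $y':=s_0(y)$, $x_j':=s_j(x_j)$ for $1\le j<n$, and $x_n':=0$. Then
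\[
\can x'_j=\varphi x'_{j+1},\qquad u^{-1}\can y'=\varphi x_1',\qquad\varphi y'=0.
\]

Let $A_1=k[t^{1/p^\infty}]/(t^2)$ and $B_1=A_1/(t)$, where $t$ has weight $1$. The Teichm\"uller elements $t_j:=[t^{1/p^j}]\in\TC_0^-(B_1)$ have weight $p^{-j}$, and satisfy $\can t_j=\varphi t_{j+1}$. Since $\bar t_0=0$, we can write $t_0=ua$, with $a\in\TC_2^-(B_1)$ of weight $1$.

Set $A=A_1\ten_kR$ and $B=B_1\ten_kR$, graded by total weight. Consider the sequence
\[
t_{n-1}x'_{n-1},\quad\ldots,\quad t_1x_1',\quad ay',\quad0,\quad0,\quad\ldots
\]
in $\TC_0^-(X_B)$. Its weights start at $(1+w)/p^{n-1}$ and are multiplied by $p$ at each step. It satisfies the hypotheses of Lemma \ref{artinlemma}; the only equation which is not immediate is
\[
\can(ay')=\can(t_0)\,u^{-1}\can(y')=\varphi(t_1x_1').
\]

We now evaluate $\theta$ on this sequence. On $\HH^k(B)=\HH^k(B_1)\ten_k\HH^k(R)$, it is the tensor product of the map $\theta_1$ for $A_1\to B_1$ with $\pi\co\HH^k(R)\to R$. Since $\theta_1$ vanishes on $\pi_0$, we have $\theta(t_jx_j')=0$. Since $t_0$ comes from $A_1$, we have $\gamma_{(t)}(\can a)=u^{-1}t$. Proposition \ref{sqzeroprop}, with $M=A_1[-2]$, then gives $\theta_1(a)=\pm t$. Finally, $\pi\circ s_0\co k\to R$ is multiplication by $\delta$. So
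\[
\theta(ay')=\pm\,\eta\ten(t\ten\delta).
\]
Lemma \ref{artinlemma} now gives the result, with $\epsilon=\pm t\ten\delta\ne0$.
\end{proof}

\begin{proposition}\label{smallprop}
Let $X$ be smooth and proper of dimension at most $p+1$, and assume that the spectral sequence from $\HH_*^k(X)$ to $\HP_*^k(X)$ degenerates. Then in Theorem B(2) we may take $I$ to be one-dimensional.
\end{proposition}
\begin{proof}
Degeneration makes $\sfI$ injective. It also makes $\THH_*(X)$ free over $k[\mu]$ \cite[\S 3]{Mat}, so $\eta$ lifts to $\tilde\eta\in\THH_{-2}(X)$.

Keep the chain and the ring $R$ from the previous proof. Let $A$ be the quotient of $R$ by all weights above $w$ and by a complement to $k\delta$ in $R_w$. Put $I=k\delta$ and $B=A/I$. We start a sequence as in Lemma \ref{artinlemma} with the images of $x'_{n-1},\ldots,x_1'$. Over $B$, we have
\[
\sfS\varphi x_1'=\sfI s_0(\eta)=\sfI(\tilde\eta\,\delta)=0.
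\]
So $\varphi x_1'=\can\zeta$ for some $\zeta$ of weight $w$, which we take as the next term.

Since $B$ has weights less than $w$, the spectrum $\THH(B)_{p^iw}$ is $p$-connective for $i\ge1$. Its tensor product with $T_X$ is then $(-1)$-connective. So $\can$ is surjective on $\pi_0$ in these weights, and the sequence can be continued indefinitely.

As $\theta$ preserves weights, only $\zeta$ contributes to $\cL(o(\sF))$. The class $\can\zeta=s_0(\varphi x_1)$ comes from $A$, so $\gamma_I(\can\zeta)=\varphi x_1\ten\delta$. Proposition \ref{sqzeroprop} gives $\sfI\theta(\zeta)=\pm\sfI\eta\ten\delta$, and hence $\theta(\zeta)=\pm\eta\ten\delta$.
\end{proof}

\section{Reduced obstructions}

For a small extension, meaning that $\m I=0$, the class $o(\sF)$ lies in $\Ext^2(\sF_k,\sF_k)\ten_kI$, and $\cL$ is the Lefschetz map of $\sF_k$. So Theorem B(1) shows that in characteristic $p$, the subspace
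\[
\cL^{-1}(\cV(\C))\subset\Ext^2(\sF_k,\sF_k)
\]
is a complete obstruction space for deformations of $\sF_k$.

In characteristic $0$, we obtain the infinitesimal form of Perry's smoothness theorem \cite[Theorem 4.1]{Per} without the hypothesis of geometric origin.

\begin{corollary}\label{smoothpropercor}
In Theorem A, let $k$ have characteristic $0$ and let $\C$ be smooth and proper over $A$. Take $\sF_0\in\C_k$ with $\cL\co\Ext^2(\sF_0,\sF_0)\to\HH^k_{-2}(\C_k)$ injective. Then $\sF_0$ lifts to $\C$ if and only if $\gamma(\ch(\sF_0))$ lies in the image of $\HN^A_0(\C)$. In that case, every lift of $\sF_0$ to a quotient of $A$ extends to $A$.
\end{corollary}
\begin{proof}
If $\sF$ is a lift, then $\gamma(\ch(\sF_0))=\ch(\sF)$ by \eqref{compat}. Conversely, the condition passes to quotients of $A$, so it suffices to treat a small extension $A\to A/I$. By Mathew's relative form of Kaledin's degeneration theorem \cite[Theorem 1.3]{Mat}, the $A$-modules $\HH_i^A(\C)$ are free and the Hodge--de Rham spectral sequence degenerates. So $\HH^k_{-2}(\C_k)\ten_kI\to\HC^A_{-2}(\C)$ is injective, and Theorem A shows that the obstruction vanishes.
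\end{proof}

Finally, we return to Bloch's map. Let $X$ be smooth of finite type over a field, and let $Z\subset X$ be given locally by a regular sequence $f_1,\ldots,f_c$. Contraction with the local fundamental class is a map to local cohomology,
\begin{equation}\label{contraction}
\sN_{Z/X}\to\cH^c_Z(\Omega_X^{c-1}),\qquad\nu\mapsto\sum_i(-1)^{i-1}\nu(f_i)\,\frac{df_1\wedge\cdots\wedge\widehat{df_i}\wedge\cdots\wedge df_c}{f_1\cdots f_c}.
\end{equation}
Bloch's map $\tau$ is obtained by taking $\H^1$ and forgetting supports (\cite[\S 6]{Blo}, \cite[\S 8]{BF}). This description has no denominators, and we use it as the definition in all characteristics.

\begin{corollary}\label{blochcor}
Let $Z\subset X$ be as above, over a perfect field $k$ of characteristic $p$. Take a small extension $I\to A\to B$ of local Artinian $k$-algebras with residue field $k$, and a flat deformation $Z'\subset X_B$ of $Z$. If $o\in\H^1(Z,\sN_{Z/X})$ is any coefficient of the obstruction $o(Z')\in\H^1(Z,\sN_{Z/X})\ten_kI$, then
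\[
V^n\tau(o)=0\quad\text{in }\H^{c+1}(X,W_{n+1}\Omega_X^{c-1})\text{, for }n\gg0.
\]
\end{corollary}
\begin{proof}
Let $\mathscr{E}$ be a sheaf of spectra on $X$. A class in $\pi_{-2}\RG(X,\mathscr{E})$ which vanishes locally lifts uniquely to $\pi_{-2}\RG(X,\tau_{\ge-1}\mathscr{E})$. It therefore has a leading term in $\H^1(X,\pi_{-1}\mathscr{E})$, natural in $\mathscr{E}$.

Let $\C$ be the category of perfect complexes on $X$ supported on $Z$, and take $\sF=\sO_{Z'}$. The class $o(\sF)$ vanishes locally, since we can lift the equations of $Z'$. Its leading term classifies the torsor of local lifts under $\mathscr{E}xt^1(\sO_Z,\sO_Z)\ten_kI=\sN_{Z/X}\ten_kI$, so it is $\pm o(Z')$.

By localisation \cite{BM}, $W_m\HH(\C)$ is the cohomology of the sheaf $W_m\HH(\sO_X)$ with supports in $Z$. Each $W_m\Omega^q_X$ has a finite filtration whose quotients are locally free for a Frobenius-twisted $\sO_X$-module structure \cite[I.3.9]{Ill}. So $\cH^a_Z(W_m\Omega^q_X)=0$ for $a\ne c$. Thus $W_m\HH(\C)=\RG(X,\mathscr{E}_m)$, for a sheaf with
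\[
\pi_{q-c}\mathscr{E}_m=\cH^c_Z(W_m\Omega_X^q).
\]

On the sheaves $\pi_{-1}$, the Lefschetz map is \eqref{contraction} up to sign. Indeed, $\sO_Z$ is locally the tensor product of the cones of the $f_i$, and $\cL$ is multiplicative. For a single equation $f$, it sends the identity to $\pm df/f$ and the generator of $\mathscr{E}xt^1$ to $\pm1/f$.

By Theorem B(1), some $V^n$ kills every coefficient of $\cL(o(\sF))$. Taking leading terms shows that $o$ maps to zero in
\[
\H^1(X,\cH^c_Z(W_{n+1}\Omega_X^{c-1}))=\H^{c+1}_Z(X,W_{n+1}\Omega_X^{c-1}).
\]
Forgetting supports gives the result.
\end{proof}

\end{document}
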